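\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[prop]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\BS}{\mathrm{BS}}
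\newcommand{\Dle}{D^{\le0}}

\begin{document}

\title[Generalized Kostka polynomials of the classical groups]
{Vanishing and positivity for the generalized Kostka polynomials of the classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a classical group, $B$ a Borel subgroup, and $\uu$ a $B$-stable subspace of the nilradical of its Lie algebra. It is proved that a line bundle of dominant weight on $G\times_B\uu$ has no higher cohomology. This establishes Broer's vanishing conjecture for cotangent bundles of partial flag varieties in types B, C and D, together with Lecouvey's positivity conjecture for $q$-analogues of Levi branching coefficients. These $q$-analogues are shown to count highest weight vectors by degree. In type A they include the polynomials that count Littlewood-Richardson tableaux by generalized charge. The proof uses galleries of lattices and a filtration of a structure sheaf by logarithmic canonical sheaves.
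\end{abstract}

\maketitle

\section{Introduction}

The Kostka-Foulkes polynomials count tableaux by charge, by a theorem of Lascoux and Sch\"utzenberger \cite{LS}. Shimozono \cite{Sh} extended this to the polynomials $K_{\la;R}(q)$ of \cite{SW}, for a dominant sequence of rectangles $R$; see also \cite{ScWa}. These polynomials are graded multiplicities in the Euler characteristic of a line bundle on the cotangent bundle of a partial flag variety of $GL(n)$. More generally, one may replace the nilradical of the parabolic by any root ideal and the rectangles by any dominant weight. In this generality Blasiak, Morse and Pun \cite{BMP} proved a tableau formula, and Kato \cite{Ka} proved the vanishing of higher cohomology conjectured by Chen and Haiman \cite{Ch}. Grantcharov \cite{Gr} has a simplified treatment of the parabolic case. All of these results are for type A.

The definition makes sense for every semisimple group. Broer's conjecture asserts that, for any parabolic subgroup and any dominant weight, the higher cohomology vanishes; see \cite{SW} and \cite{Le}. The resulting positivity was conjectured for the classical groups by Lecouvey \cite[Conjecture 3.1.4]{Le}. Outside type A, vanishing was known for the Borel subgroup \cite{Br1}, for weights that are characters of the parabolic \cite{Br2}, for minimal parabolics \cite{Ha}, and for the weights that are positive enough to be reached by the Grauert-Riemenschneider theorem \cite{Ha}, \cite{Pa}.

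In this paper vanishing is proved for every classical group, every root ideal, and every dominant weight. Thus the positivity in \cite{Sh} and the vanishing theorem of \cite{Ka} hold in all four classical families. In the parabolic case the coefficients count a basis of a branching multiplicity space by a degree statistic. Two things are not achieved. The method does not apply to exceptional groups, so Broer's conjecture remains open in types $F_4$, $E_6$, $E_7$ and $E_8$ (type $G_2$ is covered by \cite{Br1} and \cite{Ha}). Also, no tableau rule for the degree statistic is given in types B, C and D.

Several ideas in the proof have precedents. Chains of lattices and affine Bott-Samelson varieties are used in type A in \cite{Ka} and \cite{Gr}, following Lusztig \cite{Lu}. Orthogonal and symplectic nilpotent cones are realized as slices in twisted loop spaces in \cite{LWW} and \cite{CY}. He and Thomsen \cite{HT} prove vanishing theorems for orbit closures of a subgroup $K$ in a flag variety, assuming that $2\rho_K-\rho$ is dominant. The corresponding weight $\mu$ in our setting is never dominant, and this is the main difficulty. It is, however, minuscule. We commute it past the Demazure operators, in the manner of the Chevalley formula \cite{PR}, and obtain a filtration by logarithmic canonical sheaves. Hodge theory reduces their acyclicity to a topological estimate. A braid computation of the kind used for Mikado braids \cite{DG} reduces this in turn to the semismallness of one family of maps.

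Section \ref{def sec} states the main result. Section \ref{gallery sec} introduces the varieties of galleries and states their properties, from which the main theorem is deduced in Section \ref{main sec}. Those properties are proved in Section \ref{proof sec}. The standard facts that we quote are collected in Section \ref{misc sec}.

\section{Definitions}\label{def sec}

\subsection{The polynomials $K_{\la;\Psi,\gamma}$}
Let $G$ be a simply connected complex semisimple group with Lie algebra $\g$. Fix a maximal torus and a Borel subgroup $B$ containing it, and let $\Phi^+$ be the set of roots of $B$. A \textit{root ideal} is an upper order ideal $\Psi$ of $\Phi^+$ in the dominance order. Put
\[
\uu=\bigoplus_{\beta\in\Psi}\g_\beta,\qquad Z=G\times_B\uu .
\]
Let $V_\la$ be the irreducible module of highest weight $\la$. Let $\LL_\gamma$ be the line bundle on $G/B$ with fiber $\C_{-\gamma}$, or its pullback to $Z$. With $J$ the antisymmetrizer of the Weyl group and $\rho$ the half sum of the positive roots, define polynomials by
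\[
J(e^\rho)^{-1}J\Bigl(e^{\rho+\gamma}\prod_{\beta\in\Psi}(1-qe^\beta)^{-1}\Bigr)
=\sum_\la K_{\la;\Psi,\gamma}(q)\,\mathrm{ch}\,V_\la .
\]
The space $H^i(Z,\LL_\gamma)$ is graded, with components $H^i(Z,\LL_\gamma)_d=H^i(G/B,S^d\uu^*\otimes\LL_\gamma)$. By Bott's theorem,
\begin{equation}\label{euler}
K_{\la;\Psi,\gamma}(q)=\sum_{i,d}(-1)^iq^d\,[H^i(Z,\LL_\gamma)_d:V_\la^*].
\end{equation}

In the \textit{parabolic case}, $\uu$ is the Lie algebra of the unipotent radical $U$ of a standard parabolic subgroup $P=LU$. For dominant $\gamma$, the groups $H^i(Z,\LL_\gamma)$ are then the cohomology groups on $T^*(G/P)$ of the vector bundle attached to the dual of the irreducible $L$-module of highest weight $\gamma$. The polynomials $K_{\la;R}(q)$ of \cite{Sh} arise when $G$ has type A and $\gamma$ is a character of $P$.

\subsection{Notation for types B, C and D}\label{BCD}
Let $V$ have dimension $N\ge4$ and a nondegenerate bilinear form with $(w,v)=\ep(v,w)$, where $\ep=\pm1$. Let $\g$ be the Lie algebra preserving the form. Put $n=\lfloor N/2\rfloor$, and $\bar\imath=N+1-i$ for $i\in\ZZ$. Choose a basis $v_1,\dots,v_N$ with $(v_i,v_j)\ne0$ exactly when $j=\bar\imath$, and let $\epsilon_i$ be the weight of $v_i$. The points of $G/B$ are complete flags $F$ with $F_i^\perp=F_{N-i}$; in type D only one of the two families of such flags occurs. The base point has $F_i=\langle v_1,\dots,v_i\rangle$.

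In type D the sets $\{i<n\mid\epsilon_i-\epsilon_n\in\Psi\}$ and $\{i<n\mid\epsilon_i+\epsilon_n\in\Psi\}$ are initial intervals. After a diagram automorphism, which permutes the dominant weights, we may and do assume that the first is contained in the second.

\begin{lem}\label{theta}
There are a weakly increasing function $\theta$ on $[1,N]$ with $0\le\theta(j)<j$, and an integer $0\le r\le n$ with $\theta(N-r)\le r$, such that
\[
Z=\{(x,F)\in\g\times G/B\mid xF_j\subset F_{\theta(j)}\text{ for }1\le j\le N-r\}.
\]
In type D one may take $r<n$.
\end{lem}

\begin{ex}
Let $G=Sp(6)$ and $L=GL(1)\times GL(1)\times Sp(2)$, so that $\Psi=\Phi^+-\{2\epsilon_3\}$. Then $\theta=(0,1,2,2,4,5)$ and $r=2$.
\end{ex}

\subsection{Main result}

\begin{thm}\label{main}
Suppose that each simple factor of $G$ has type A, B, C or D. For every root ideal $\Psi$ and every dominant weight $\gamma$,
\[
H^i(G\times_B\uu,\LL_\gamma)=0\qquad\text{for all }i>0.
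\]
Consequently $K_{\la;\Psi,\gamma}(q)=\sum_dq^d\,[H^0(Z,\LL_\gamma)_d:V_\la^*]$ has nonnegative coefficients.
\end{thm}

In the parabolic case, fix $\zeta$ in the center of the Lie algebra of $L$ whose centralizer is $L$. For $x\in\uu$ let $u(x)$ be the unique element of $U$ that conjugates $\zeta$ to $\zeta+x$. Let $M\subset V_\la$ be the space of $L$-highest weight vectors of weight $\gamma$. Let $M_d$ consist of the $v\in M$ for which the polynomial map $x\mapsto u(x)v$ has degree at most $d$.

\begin{cor}\label{degree}
For $G$ as in Theorem \ref{main}, any standard parabolic subgroup, and dominant $\gamma$,
\[
K_{\la;\Psi,\gamma}(q)=\sum_{d\ge0}q^d\dim(M_d/M_{d-1}).
\]
\end{cor}

In the setting of \cite{Sh}, $\dim M$ is the number of Littlewood-Richardson tableaux of shape $\la$. The main theorem there says that these degrees have the same distribution as the generalized charge.

\section{Galleries of lattices}\label{gallery sec}

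The notation of section \ref{BCD} is in force.

\subsection{Periodic flags and forms}
Define $e_i\in V((z))$ for $i\in\ZZ$ by $e_i=z^{-1}v_i$ for $1\le i\le N$ and $e_{i-N}=ze_i$. Let $E_i$ be the $\C[[z]]$-lattice spanned by the $e_j$ with $j\le i$, so that $E_0=V[[z]]$. Let $\bG$ be the group of $\C((z))$-linear automorphisms of $V((z))$ with determinant in $\C[[z]]^\times$.

A \textit{periodic flag} is a $\bG$-translate $\La=(\La_i)_{i\in\ZZ}$ of $E=(E_i)$. Let $I$ be the stabilizer of $E$, and $\Gr_k$ the $\bG$-orbit of the lattice $E_k$. For $k\in\ZZ/N\ZZ$ let $P_k$ be the stabilizer of all $E_i$ with $i\not\equiv k$. The affine symmetric group $\widetilde S_N$, with simple reflections $s_k$, embeds in $\bG$ by $we_i=e_{w(i)}$.

A \textit{form} is a $\C$-bilinear pairing on $V((z))$ of the shape
\[
h(v,w)=\mathrm{Res}_{z=0}\,\bigl(v(-z),H(z)w(z)\bigr),\qquad H(-z)^*=-H(z),
\]
where $H\in\mathrm{End}(V)((z))$ and $*$ is the adjoint. We identify $h$ with $H$. One has $h(w,v)=\ep h(v,w)$ and $h(zv,w)=-h(v,zw)$. These are the only relations among the coordinates $h(e_i,e_j)$. In particular
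\begin{equation}\label{parity}
h(e_i,e_{i+jN})\text{ vanishes for all $h$ if and only if }(-1)^j=-\ep .
\end{equation}
The group $\bG$ acts on the space of forms. Let $\Q$ be the invariant open subset where $\det H$ has valuation at most $N$. Let $\Q_{\ge m}$ be the vector space of all forms with $H\equiv0\pmod{z^m}$.

A periodic flag $\La$ is \textit{self-dual} for $h\in\Q$ if $h(\La_i,\La_{N-i})=0$ for all $i$. In that case a comparison of determinants shows that $\det H$ has valuation exactly $N$ and that $\La_i^\perp=\La_{N-i}$. Let $\Q_E$ be the set of $h\in\Q$ for which $E$ is self-dual. It is defined by $h(e_i,e_j)=0$ for $i+j\le N$ and $h(e_i,e_{\bar\imath})\ne0$ for all $i$. In type D, a self-dual flag determines one more lattice $\La_n'$, namely the other isotropic line of the plane $\La_{n+1}/\La_{n-1}$.

Every subset and sheaf below lives where $H$ has a pole of bounded order and the lattices are bounded, and is pulled back from the quotient by $\Q_{\ge m}$ for large $m$. All statements refer to these quotients, which are ordinary varieties. Dimensions are normalized by subtracting $\dim\Q_E/\Q_{\ge m}$. This normalized dimension does not depend on $m$. It is $\bG$-invariant, because each $P_k$ preserves arbitrarily small lattices in the space of forms.

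\subsection{The varieties $X_\bi$}
Let $\bi=(i_1,\dots,i_p)$ be a word in $\ZZ/N\ZZ$. The Bott-Samelson variety $\BS_\bi$ consists of the sequences of periodic flags $\La^0,\La^1,\dots,\La^p=E$ such that $\La^{j-1}_k=\La^j_k$ for $k\not\equiv i_j$. Define
\begin{align*}
X_\bi&=\{(h,\La^\bullet)\in\Q\times\BS_\bi\mid\La^0\text{ is self-dual for }h\}\\
&\cong P_{i_p}\times_I\dots\times_IP_{i_1}\times_I\Q_E .
\end{align*}
This is open in a vector bundle over $\BS_\bi$, and it is projective over $\Q$. The divisors $D_j=\{\La^{j-1}=\La^j\}$ have simple normal crossings. For a subword $\bi'$, the variety $X_{\bi'}$ is the intersection of the $D_j$ over the omitted positions.

A \textit{pattern} is an $N$-periodic sequence $\nu=(\nu_i)$ of zeroes and ones. The group $\widetilde S_N$ acts by $(w\nu)_{w(i)}=\nu_i$. The relevant pattern is
\[
(\mu_1,\dots,\mu_N)=\begin{cases}(1^n,0^n)&\text{if }\ep=-1,\\(0^n,1^{N-n})&\text{if }\ep=1.\end{cases}
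\]
Put $\mu^0=\mu$ and $\mu^j=s_{i_j}\mu^{j-1}$. The position $j$ of $\bi$ is \textit{raising} if $\mu^{j-1}_{i_j}<\mu^{j-1}_{i_j+1}$. Let $\partial_\bi$ be the sum of the $D_j$ over the positions that are not raising.

\begin{prop}\label{filt}
The sheaf $\OO_{X_\bi}$ has a finite filtration in which each subquotient is isomorphic to $\omega_{X_{\bi'}}(\partial_{\bi'})$ for some subword $\bi'$ of $\bi$.
\end{prop}

\subsection{The support estimate}
Let $\X$ be a product of $\Q$ and finitely many of the $\Gr_k$, with the diagonal action of $\bG$. A constructible complex on $\X$ lies in $\Dle$ if, for every $i$, the support of its $i$-th cohomology sheaf has dimension at most $-i$. All functors on such complexes are derived.

Let $\M_\bi$ be the perverse sheaf on $X_\bi$ obtained from $\QQ[p]$ on the complement of $\bigcup D_j$ by extending by zero across the raising $D_j$ and by direct image across the others. The order of the extensions is immaterial, since the divisors cross normally.

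\begin{thm}\label{support}
Let $f:X_\bi\to\X$ record the form $h$ and any finite list of lattices, each of which is some $\La^j_k$ or, in type D, $(\La^0)'_n$. Then $f_*\M_\bi\in\Dle$.
\end{thm}

The theorem is proved by induction along $\bi$, for which a stronger property is needed. For $w\in\widetilde S_N$ and an $I$-equivariant complex $\M$ on $\X$, consider the twisted product of $\QQ[\ell(w)]$ and $\M$ on $IwI\times_I\X$. Let $\Delta_w\M$ and $\nabla_w\M$ be its $!$- and $*$-direct images under the action map to $\X$. Say that $u\in\widetilde S_N$ \textit{raises} the pattern $\nu$ if
\[
i<j\text{ and }u(i)>u(j)\quad\Longrightarrow\quad\nu_i=0\text{ and }\nu_j=1 .
\]
Call $\M$ \textit{$\nu$-good} if $\Delta_u\M\in\Dle$ for every $u$ that raises $\nu$. Taking $u=1$ shows that a good complex lies in $\Dle$.

\begin{prop}\label{closure}
Let $\M$ be $\nu$-good.
\begin{enumerate}
\item If $\nu_k<\nu_{k+1}$ then $\Delta_{s_k}\M$ is $s_k\nu$-good. Otherwise $\nabla_{s_k}\M$ is $s_k\nu$-good.
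\item If $\delta$ is the skyscraper sheaf at $E_k\in\Gr_k$, then $\M\boxtimes\delta$ is $\nu$-good on $\X\times\Gr_k$.
\end{enumerate}
\end{prop}

\begin{prop}\label{base}
Let $\A$ be the constant sheaf on $\Q_E\subset\Q$ or, in type D, on the graph of the map $\Q_E\to\Gr_n$ given by $E_n'$. Then $\A$ is $\mu$-good.
\end{prop}

\section{Proof of main theorem}\label{main sec}

By the K\"unneth formula we may assume that $G$ is simple. Suppose first that it has type B, C or D, and take $\theta$ and $r$ from Lemma \ref{theta}. The plan is to dominate $Z$ by a base change of a suitable $X_\bi$.

\subsection{The word}
Define nonempty intervals
\[
C_{N-r}=[r,N-r],\qquad C_j=[\theta(j+1),j]\quad\text{for }0\le j<N-r.
\]
The $s_k$ with $k\notin C_j+N\ZZ$ generate a finite group. Let $\bi_j$ be a reduced word for its longest element, and let $\bi=\bi_{N-r}\cdots\bi_1\bi_0$. In a gallery of type $\bi$, write
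\[
\La^0=\La^{[N-r+1]},\ \La^{[N-r]},\ \dots,\ \La^{[0]}=E
\]
for the flags at the ends of the blocks. Then $\La^{[j+1]}_i=\La^{[j]}_i$ for $i\in C_j$, and every sequence of flags with this property comes from a gallery.

\begin{ex}
In the example above, $C_4=[2,4]$, $C_3=[2,3]$, $C_2=\{2\}$, $C_1=\{1\}$ and $C_0=\{0\}$.
\end{ex}

For a point of $X_\bi$ put $L_i=\La^{[i]}_i$ for $0\le i\le N-r$. Since $\theta$ is weakly increasing, $L_i=\La^{[j]}_i$ whenever $\theta(j)\le i\le j\le N-r$. Since $\theta(N-r)\le r$, also $L_i=\La_i^0$ for $r\le i\le N-r$. Hence we have a chain with one-dimensional steps,
\begin{equation}\label{chain}
\begin{gathered}
E_0=L_0\subset L_1\subset\dots\subset L_{N-r},\qquad zL_j\subset L_{\theta(j)},\\
L_i^\perp=L_{N-i}\quad\text{for }r\le i\le N-r.
\end{gathered}
\end{equation}
In particular $h(E_0,E_0)=0$, that is, $h\in\Q_{\ge0}$.

Conversely, for $h\in\Q$ every chain \eqref{chain} arises in this way. For $1\le j\le N-r$, complete $L_{\theta(j)}\subset\dots\subset L_j$ arbitrarily to a periodic flag $\La^{[j]}$. Complete $L_r\subset\dots\subset L_{N-r}$ to a self-dual flag $\La^0$ by choosing a complete isotropic flag in $L_r/zL_{N-r}$, which carries the nondegenerate pairing $h(v,z^{-1}w)$.

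\subsection{The base change}
For $x\in\g$ the matrix $H=z-x$ is a form in $\Q$. Its determinant has valuation $N$ exactly when $x$ is nilpotent. In that case
\begin{equation}\label{dictionary}
V\longrightarrow E_0^\perp/E_0,\qquad v\longmapsto(z-x)^{-1}v
\end{equation}
is an isomorphism. It carries $x$ to $z$ and the form of $V$ to $-h$.

Fix a large $m$, let $\Gamma$ be the group of $\C[z]/z^m$-linear automorphisms of $V[z]/z^m$, and let $S=\Gamma\times\g$. The map
\[
S\longrightarrow\Q_{\ge0}/\Q_{\ge m},\qquad(g,x)\longmapsto g\cdot(z-x)
\]
is smooth. Indeed, the image of its differential at $(1,x)$ contains the constant forms and all $\xi(-z)^*(z-x)+(z-x)\xi$. If $H_kz^k$ is a form with $0<k<m$, then $\xi=\frac12H_kz^{k-1}$ produces $H_kz^k$ plus a term of degree $k-1$. So the differential is onto.

Let $X^S_\bi$ be the base change of $X_\bi$ to $S$. It is smooth, and projective over $S$. At each of its points $x$ is nilpotent. By \eqref{dictionary} the lattices $g^{-1}L_i$ give subspaces $F_i\subset V$ for $i\le N-r$. These extend uniquely to a complete flag with $F_i^\perp=F_{N-i}$, and $xF_j\subset F_{\theta(j)}$ for $j\le N-r$. Let $X\subset X^S_\bi$ be the open and closed subset where $F\in G/B$; this is a restriction only in type D. Lemma \ref{theta} and the converse above give a projective surjection
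\[
\phi:X\longrightarrow\Gamma\times Z .
\]
By Lemma \ref{split} it is enough to show that $\phi^*\LL_\gamma$ has no higher cohomology.

\subsection{Conclusion}
The bundle $\LL_\gamma$ is the pullback of an ample bundle $\mathcal N$ on a partial flag variety $G/P_\gamma$. Let $f:X\to S\times G/P_\gamma$ be the resulting map. The filtration of Proposition \ref{filt} pulls back to $X$, since the base change is smooth with trivial relative canonical bundle. So it suffices to prove, for each subword $\bi'$ and $X'=X\cap X^S_{\bi'}$, that
\begin{equation}\label{goal}
H^i\bigl(X',\omega_{X'}(\partial_{\bi'})\otimes f^*\mathcal N\bigr)=0\qquad\text{for }i>0.
\end{equation}

A point of $G/P_\gamma$ is a list of some of the subspaces $F_1,\dots,F_n$. The one exception is in type D, where the simple root $\epsilon_{n-1}-\epsilon_n$ corresponds to the other maximal isotropic subspace containing $F_{n-1}$. Under \eqref{dictionary} these subspaces correspond to lattices $L_i=\La_i^{[i]}$ and, since $r<n$ in type D, to $(\La^0)'_n$.

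Apply Theorem \ref{support} to $\bi'$ and this list of lattices, and make the smooth base change to $S$. Over $S$, the map recording these lattices is $f$ followed by an injective proper map defined on the image of $f$. Such a map does not affect the support condition. Hence the perverse sheaf on $X'$ obtained from $\M_{\bi'}$ has direct image under $f$ in perverse degrees $\le0$. Now \eqref{goal} follows from Lemma \ref{hodge}.

Type A is Kato's theorem \cite{Ka}, and it also follows from type C. Given a root ideal $\Psi$ and a partition $\gamma$ for $GL(n)$, add to $\Psi$ all the roots $\epsilon_i+\epsilon_j$ of $Sp(2n)$, and call the resulting subspace $\uu'$. Let $\pi$ project the flag variety of $Sp(2n)$ to the Lagrangian Grassmannian. Vanishing for the weights $\gamma+(k^n)$ with $k\gg0$ gives $R^i\pi_*(S^d\uu'^*\otimes\LL_\gamma)=0$ for $i>0$. On a fiber of $\pi$, the bundle $S^d\uu^*$ is a direct summand of $S^d\uu'^*$, which gives the vanishing for $GL(n)$.

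The last assertion of Theorem \ref{main} follows from \eqref{euler}. \qed

\section{Proofs}\label{proof sec}

\subsection{Proof of Lemma \ref{theta}}
Let $\Theta$ be the set of matrix positions $(i',j')$ such that $\epsilon_i-\epsilon_j\in\Psi$ for some $i'\le i<j\le j'$. It is stable under $(i,j)\mapsto(\bar\jmath,\bar\imath)$. For $a\le b$ the weight $\epsilon_a-\epsilon_b$ is a sum of positive roots, except for $(a,b)=(n,n+1)$ in type D. That case is covered by the assumption in section \ref{BCD}. So every root that occurs at a position of $\Theta$ lies in $\Psi$, and $\uu$ is the set of $x\in\g$ supported on $\Theta$.

Let $\theta(j)$ be the number of positions of $\Theta$ in column $j$, and $r$ the number of $i$ with $(i,\bar\imath)\in\Theta$. Then $(r+1,N-r)\notin\Theta$, so $\theta(N-r)\le r$. In type D we have $(n,n+1)\notin\Theta$, so $r<n$. Finally, if $(i,j)\notin\Theta$ and $j>N-r$, then $i>r$. The vanishing of this entry is therefore implied by that of the entry $(\bar\jmath,\bar\imath)$, which lies in a column $\le N-r$. \qed

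\subsection{Proof of Proposition \ref{filt}}
Let $\ell_i=(\La_i/\La_{i-1})^*$, a line bundle on $\bG/I$ that depends only on $i$ modulo $N$. For a pattern $\nu$, let $\ell^j_\nu$ be the bundle $\bigotimes_{i=1}^N\ell_i^{\nu_i}$ evaluated at the flag $\La^j$. We first show that
\begin{equation}\label{canonical}
\OO_{X_\bi}\cong\omega_{X_\bi}(D_1+\dots+D_p)\otimes\ell^0_\mu .
\end{equation}

Let $\E$ be the vector bundle on $\BS_\bi$ of forms satisfying $h(\La^0_i,\La^0_{N-i})=0$ for all $i$, taken modulo $\Q_{\ge m}$. Then $\omega_{X_\bi}$ is the pullback of $\omega_{\BS_\bi}\otimes(\det\E)^{-1}$. A line bundle on $\BS_\bi$ is determined by its degrees on the $p$ curves $\bigcap_{l\ne j}D_l$, and $\La^0$ identifies the $j$-th of these with $P_k/I$, where $k=i_j$. On this curve $\omega_{\BS_\bi}(\sum D_l)$ has degree $-1$ \cite[Section 8.1]{Ku}, and $\ell^0_\mu$ has degree $\mu_k-\mu_{k+1}$.

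Let $\E^+\supset\E$ be defined by the conditions with $i\not\equiv\pm k$ only. It is constant along the curve. So \eqref{canonical} amounts to
\[
\deg(\E^+/\E)=1-\mu_k+\mu_{k+1}.
\]
The right side is $1-\ep$ for $k\equiv0$, is $1+\ep$ for $k\equiv n$, and is $1$ otherwise. The left side is computed as follows.
\begin{enumerate}
\item If $2k\not\equiv0,\pm1$, then $\E^+/\E=\ell_k\otimes\ell_{N-k}$, of degree $1$.
\item If $2k\equiv0$, then $\E^+/\E$ is $\ell_k^2$ or zero, according to \eqref{parity}. The degree is $1-\ep$ for $k\equiv0$, and $1+\ep$ for $k\equiv n=N/2$.
\item If $N=2n+1$ and $k\equiv n$ or $n+1$, then $\E^+/\E$ is filtered by $\ell_n^2$ and $\ell_n\otimes\ell_{n+1}$. The degree is $2$ for $k\equiv n$, and $1$ for $k\equiv n+1$.
\end{enumerate}
This proves \eqref{canonical}.

For $k=i_j$, the natural map $\La^{j-1}_k/\La^j_{k-1}\to\La^j_{k+1}/\La^j_k$ has zero divisor $D_j$. Therefore
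\begin{equation}\label{move}
\ell^{j-1}_\nu\cong\ell^j_{s_k\nu}\bigl((\nu_k-\nu_{k+1})D_j\bigr).
\end{equation}
Starting from \eqref{canonical}, we move the twist from $\La^0$ to $\La^p$. At step $j$ we have sheaves of the shape
\[
\omega_{X'}(D+D_j+\dots+D_p)\otimes\ell^{j-1}_\nu .
\]
Here $X'$ is obtained by omitting some letters before $j$, the pattern $\nu$ is obtained from $\mu$ by the retained letters before $j$, and $D$ is the sum of their non-raising divisors.

If $\nu_k=\nu_{k+1}$, then \eqref{move} replaces $\ell^{j-1}_\nu$ by $\ell^j_{s_k\nu}$. If $\nu_k<\nu_{k+1}$, it does the same and removes $D_j$ from the sum. If $\nu_k>\nu_{k+1}$, then the sections vanishing on $D_j$ form the subsheaf
\[
\omega_{X'}(D+D_j+\dots+D_p)\otimes\ell^j_{s_k\nu}.
\]
By adjunction the quotient is $\omega_{X'\cap D_j}(D+D_{j+1}+\dots+D_p)\otimes\ell^j_\nu$, which corresponds to omitting the letter $j$. In each case we obtain sheaves of the required shape for step $j+1$. At the end $\ell^p_\nu$ is trivial, because $\La^p=E$. \qed

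\subsection{Proof of Proposition \ref{closure}}
For a pattern $\nu$ with $|\nu|$ ones in each period and an integer $k>0$, define $t_k\in\widetilde S_N$ by
\[
t_k(i)=i-kN\nu_i+k|\nu|.
\]
This element raises $\nu$.

\begin{lem}\label{braid}
Suppose that $\Delta_{t_k}\M\in\Dle$ for all large $k$. Then $\M$ is $\nu$-good, and the conclusion of Proposition \ref{closure}(1) holds.
\end{lem}

\begin{proof}
Let $c_1,\dots,c_l$ be a word and $w_j=s_{c_j}\cdots s_{c_1}$. At step $j$ put $a=w_{j-1}^{-1}(c_j)$ and $b=w_{j-1}^{-1}(c_j+1)$. Assume that $a<b$ at each step where $\nu_a=\nu_b$. Starting with $\M$, apply $\Delta_{s_{c_j}}$ at the steps where $\nu_a<\nu_b$, and $\nabla_{s_{c_j}}$ at the other steps. We claim that the result lies in $\Dle$.

The element $w_jt_k^{-1}$ is longer than $w_{j-1}t_k^{-1}$ exactly when $t_k(a)<t_k(b)$. For large $k$ this happens exactly at the steps where $\nabla$ is applied. By Lemma \ref{conv}(1) we have $\M\cong\nabla_{t_k^{-1}}\Delta_{t_k}\M$, and by induction the complex after $j$ steps is
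\[
\nabla_{w_jt_k^{-1}}\,\Delta_{t_k}\M .
\]
This lies in $\Dle$ by Lemma \ref{conv}(2), proving the claim.

Apply the claim to a reduced word for an element $u$ that raises $\nu$. Every step has $\nu_a<\nu_b$, so $\Delta_u\M\in\Dle$. Next apply it to a single letter $c$ followed by a reduced word for an element that raises $s_c\nu$. The first step has $(a,b)=(c,c+1)$, and all later steps have $\nu_a<\nu_b$. This gives the second assertion.
\end{proof}

Part (1) of the proposition follows. For part (2), let $u$ raise $\nu$. Write $u=u'u''$, where $u''$ fixes $E_k$ and $u'$ is the minimal representative of its coset modulo the stabilizer of $E_k$. The inversions of $u''$ are among those of $u$, so $u''$ raises $\nu$. Therefore
\[
\Delta_{u''}(\M\boxtimes\delta)=(\Delta_{u''}\M)\boxtimes\delta\in\Dle .
\]
The map $Iu'I/I\to\Gr_k$ is injective. So $\Delta_{u'}$ acts on this complex through the $!$-direct image along an injective map $Iu'I\times_I\X\to\X\times\Gr_k$, and this preserves the support condition. \qed

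\subsection{Proof of Proposition \ref{base}}
By Lemma \ref{braid} it is enough to show that $\Delta_t\A\in\Dle$ for $t=t_k$, formed with the pattern $\mu$. Let $\mathcal S=ItI\times_I\Q_E$. This is the set of pairs $(h,\La)$ with $\La\in ItE$ self-dual for $h$, and it has dimension $\ell(t)$. We prove the following.
\begin{quote}
$(*)$\quad For each $d$, the points of $\mathcal S$ at which the fiber of $\mathcal S\to\Q$ has local dimension at least $d$ form a set of codimension at least $d$.
\end{quote}
This suffices. The complex $\Delta_t\A$ is $\pi_!\QQ[\ell(t)]$ for a map $\pi$ on $\mathcal S$ whose fibers are contained in those of $\mathcal S\to\Q$. By $(*)$, the points over which $\pi$ has a fiber of dimension at least $d$ form a set of dimension at most $\ell(t)-2d$. A stalk in degree $i$ vanishes unless the fiber has dimension at least $(i+\ell(t))/2$.

Let $\sA=\{i\mid\mu_i=1\}$, $\sB=\{i\mid\mu_i=0\}$ and $\sC=\{\bar b\mid b\in\sB\}$. Then $\sC\subset\sA$. The difference $\sA-\sC$ is $n+1+N\ZZ$ in type B and is empty otherwise.

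\smallskip
\textit{The tangent space.} Using first $I$ and then $t^{-1}$, we may assume that $\La=E$ and $h\in\Q_E$. Codimensions are then measured in $\Q_E$. The fiber becomes the set of self-dual flags in the orbit of $E$ under $I'=t^{-1}It$.

The tangent space to that orbit at $E$ consists of the $z$-linear maps $\xi$ with
\[
\xi e_a=0\quad(a\in\sA),\qquad
\xi e_b=\sum_{a\in\sA,\ 0<a-b<kN}y_{a,\bar b}\,e_a\quad(b\in\sB).
\]
Thus the coordinates $y_{a,a'}=y_{a+N,a'-N}$ are indexed by $a\in\sA$ and $a'\in\sC$ with $N+2\le a+a'\le(k+1)N$. The Zariski tangent space to the fiber is cut out by
\begin{equation}\label{tangent}
h(\xi e_i,e_j)+h(e_i,\xi e_j)=0\qquad\text{for }i+j\le N .
\end{equation}

\smallskip
\textit{A normal form.} Let $I_\sA\subset I$ be the subgroup that preserves the closed span of the $e_a$ with $a\in\sA$ and fixes the $e_b$ with $b\in\sB$. Define $I_\sB$ symmetrically. Both lie in $I\cap I'$.

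Consider the array of values $h(e_a,e_{a'})$ for $a,a'\in\sA$ with $N<a+a'\le(k+1)N$. Call $a+a'$ the degree of the entry. These arrays form a finite-dimensional vector space with an action of $I_\sA$, and $\Q_E$ maps smoothly to it. We claim that each orbit contains an array whose nonzero entries are exactly those at the positions $(a,\sigma(a))$, where $\sigma$ is a partially defined involution of $\sA$ with $\sigma(a+N)=\sigma(a)-N$.

To see this, treat the degrees $s$ in increasing order. Suppose that an entry $(a,a')$ of degree $s$ is nonzero and that $\sigma(a)$ was defined in a lower degree. Then $\sigma(a)<a'$. Adding a multiple of $e_{\sigma(a)}$ to $e_{a'}$, $z$-linearly, clears this entry and those tied to it by the relations, and changes no other entry of degree at most $s$. After these clearings, the nonzero entries of degree $s$ join indices where $\sigma$ is undefined. Each index meets only one entry of degree $s$, so they extend $\sigma$. This proves the claim.

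The nonzero entries can be rescaled by the diagonal torus, so $\sigma$ determines the orbit, and there are finitely many orbits. Put $\sigma(a)=\infty$ where $\sigma$ is undefined. Because $h(e_i,e_{\bar\imath})\ne0$, we have $\sigma(a)=\bar a$ for $a\in\sA-\sC$. For $a\in\sC$ we have $a+\sigma(a)\ge N+2$, and $\sigma(a)$ is in $\sC$ or is $\infty$.

Finally, the pairing between the $e_b$ with $b\in\sB$ and the $e_a$ with $a\in\sC$ is triangular and nondegenerate. Using $I_\sB$ we may assume that $h(e_b,e_a)=0$ for these indices unless $a=\bar b$.

\smallskip
\textit{Two bounds.} A \textit{pair} is an element $(a,a')\in\sC\times\sC$ with $N+2\le a+a'\le(k+1)N$, identified with $(a',a)$ and with $(a+N,a'-N)$. It is \textit{diagonal} if $a'=a+jN$ for some $j$, and then its \textit{sign} is $\ep(-1)^j$. Define two numbers:
\begin{itemize}
\item $d_\sigma$ counts the pairs with $a'\le\sigma(a)$ and $a\le\sigma(a')$, omitting the positive diagonal ones;
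\item $c_\sigma$ counts the pairs with $a'<\sigma(a)$ and $a<\sigma(a')$, omitting the negative diagonal ones.
\end{itemize}

The tangent space to the fiber has dimension at most $d_\sigma$. Indeed, take \eqref{tangent} with $i\in\sB$ and $j\in\sA$. It involves only entries of degree less than $(k+1)N$, and it says that $y_{a,a'}=0$ whenever $\sigma(a)<a'$. In particular $y_{a,a'}=0$ for $a\notin\sC$. Now take \eqref{tangent} with $i,j\in\sB$. It says that $y_{a,a'}$ is a fixed nonzero multiple of $y_{a',a}$. For a positive diagonal pair its two terms are equal, so $y_{a,a'}=0$.

The orbit of the array has codimension at least $c_\sigma$. Indeed, for $\eta$ in the Lie algebra of $I_\sA$, the number $h(\eta e_a,e_{a'})+h(e_a,\eta e_{a'})$ can be nonzero only if $\sigma(a')\le a$ or $\sigma(a)\le a'$. So the coordinates counted by $c_\sigma$ vanish on the tangent space to the orbit, and they are linearly independent by \eqref{parity}.

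To prove $(*)$ it remains to show that $d_\sigma\le c_\sigma$.

\smallskip
\textit{The comparison.} A nondiagonal pair is counted by $d_\sigma$ and not by $c_\sigma$ exactly when $a'=\sigma(a)$. There is one such pair for each $2$-cycle of $\sigma$ on $\sC$ modulo $N$.

For the diagonal pairs, fix $a\in\sC\cap[1,N]$. This set is $[1,n]$ if $\ep=-1$ and $[N+1-n,N]$ if $\ep=1$. So the inequality $2a+jN\ge N+2$ means $j\ge j_0$, where $j_0=1$ if $\ep=-1$ and $j_0=0$ if $\ep=1$. In both cases the first diagonal pair is positive, and the signs then alternate.

Let $n_a$ be the number of pairs $(a,a+jN)$ with $a+jN\le\sigma(a)$. They contribute $\lfloor n_a/2\rfloor$ to $d_\sigma$. If $\sigma(a)\not\equiv a$, they contribute $\lceil n_a/2\rceil$ to $c_\sigma$. If $\sigma(a)\equiv a$, then the last of them is $(a,\sigma(a))$, which is positive by \eqref{parity} and is not counted by $c_\sigma$. In that case they contribute $\lfloor n_a/2\rfloor$ to $c_\sigma$.

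Now consider a $2$-cycle, with $a<a'$ in $\sC\cap[1,N]$. Then $\sigma(a)=a'+jN$ and $\sigma(a')=a+jN$ for some $j\ge j_0$. Since $0<a'-a<N$ and $a+a'+jN\le(k+1)N$, we get
\[
n_a=j-j_0+1,\qquad n_{a'}=j-j_0 .
\]
One of these is odd. So the diagonal pairs of $a$ and $a'$ contribute one more to $c_\sigma$ than to $d_\sigma$, which compensates for the nondiagonal pair of this $2$-cycle. Hence $d_\sigma\le c_\sigma$. \qed

\begin{ex}
Let $N=4$, $\ep=1$ and $k=1$. The pairs are $(3,3)$, $(3,4)$ and $(4,4)$. If $\sigma$ is nowhere defined, then $d_\sigma=1$ and $c_\sigma=3$. If $\sigma(3)=4$, then $d_\sigma$ counts only $(3,4)$ and $c_\sigma$ counts only $(3,3)$, so equality holds.
\end{ex}

\subsection{Proof of Theorem \ref{support}}
In the description $X_\bi=P_{i_p}\times_I\dots\times_IP_{i_1}\times_I\Q_E$, the point $[g_p,\dots,g_1,h]$ has flags $\La^j=g_p\cdots g_{j+1}E$, and $D_j$ is given by $g_j\in I$. The sheaf $\M_\bi$ is the twisted product of the extensions from the cells $Is_{i_j}I$.

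Hence $f_*\M_\bi$ is built as follows. Start with $\A$, using the graph if $(\La^0)'_n$ is recorded. For $j=1,\dots,p$ apply $\Delta_{s_{i_j}}$ if $j$ is raising and $\nabla_{s_{i_j}}$ if it is not. For each recorded lattice $\La^j_k$, take the external product with the skyscraper sheaf at $E_k$ after $j$ steps. By Propositions \ref{base} and \ref{closure}, the complex after $j$ steps is $\mu^j$-good. In particular the last one lies in $\Dle$. \qed

\subsection{Proof of Corollary \ref{degree}}
The argument is Brylinski's \cite{Bry}, in the parabolic form used by Hague \cite{Ha}. Let $R_d$ be the $B$-module of polynomial functions of degree at most $d$ on $\zeta+\uu$, so that $R_d/R_{d-1}=S^d\uu^*$. By Theorem \ref{main} and induction, $H^1(G/B,R_d\otimes\LL_\gamma)=0$. So the coefficient of $q^d$ in $K_{\la;\Psi,\gamma}(q)$ is the difference of the multiplicities of $V_\la^*$ in $H^0(G/B,R_d\otimes\LL_\gamma)$ and in $H^0(G/B,R_{d-1}\otimes\LL_\gamma)$.

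By Frobenius reciprocity the first multiplicity is the dimension of the space of maps $\psi:\zeta+\uu\to V_\la$ of degree at most $d$ with $\psi(by)=\gamma(b)^{-1}b\psi(y)$ for $b\in B$. Since $\zeta+\uu\cong B/(B\cap L)$, these are the maps $\zeta+x\mapsto u(x)v$ with $v\in M_d$. \qed

\section{Sheaf-theoretic miscellany}\label{misc sec}

\subsection{Convolution}

\begin{lem}\label{conv}
\begin{enumerate}
\item If $\ell(vw)=\ell(v)+\ell(w)$, then $\nabla_v\nabla_w\cong\nabla_{vw}$ and $\Delta_v\Delta_w\cong\Delta_{vw}$. The functors $\Delta_w$ and $\nabla_{w^{-1}}$ are mutually inverse.
\item $\nabla_w$ preserves $\Dle$.
\end{enumerate}
\end{lem}

Part (1) consists of the usual relations among standard and costandard sheaves in the affine Hecke category \cite{AB}, which acts on $I$-equivariant complexes on $\X$ by convolution. Part (2) is Artin's theorem on affine morphisms \cite[4.1.1]{BBD}, since $IwI/I$ is an affine space.

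\subsection{Hodge theory}

\begin{lem}\label{hodge}
Let $D+D'$ be a reduced simple normal crossing divisor on a smooth variety $X$. Let $\M$ be the extension of $\QQ[\dim X]$ from the complement, by direct image across $D$ and by zero across $D'$. Let $f:X\to Y$ be a projective morphism to a smooth variety $Y$ that is projective over an affine variety, and let $\mathcal N$ be an ample line bundle on $Y$. If $f_*\M$ lies in perverse degrees $\le0$, then
\[
H^i(X,\omega_X(D)\otimes f^*\mathcal N)=0\qquad\text{for }i>0 .
\]
\end{lem}

\begin{proof}
The sheaf $\M$ underlies a mixed Hodge module. The first nonzero step of the Hodge filtration on its right $\mathcal D$-module is $\omega_X(D)$. By Saito's strictness theorem for projective direct images \cite[Theorem 2.14]{Sa}, $R^if_*\omega_X(D)$ is the corresponding step for the $i$-th perverse cohomology of $f_*\M$. It therefore vanishes for $i>0$. The Ambro-Fujino form of Koll\'ar's vanishing theorem \cite[Theorem 6.3]{Fu} gives $H^i(Y,f_*\omega_X(D)\otimes\mathcal N)=0$ for $i>0$. The Leray spectral sequence finishes the proof.
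\end{proof}

\begin{lem}\label{split}
Let $\phi:X\to Y$ be a projective surjection of complex varieties, with $Y$ smooth and connected. For a line bundle $\LL$ on $Y$, the map $H^i(Y,\LL)\to H^i(X,\phi^*\LL)$ is injective.
\end{lem}

\begin{proof}
Replacing $X$ by a resolution of a multisection, we may assume that $X$ is smooth and $\phi$ is generically finite. Pullback of top forms gives a map $\OO_X\to\omega_{X/Y}$. Composing with the trace $R\phi_*\omega_{X/Y}\to\OO_Y$ and dividing by $\deg\phi$ splits $\OO_Y\to R\phi_*\OO_X$. Now use the projection formula.
\end{proof}

\end{document}
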